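\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rec}{rec}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cyc}{\chi_{\mathrm{cycl}}}
\newcommand{\fOrd}{\mathbb{O}\mathrm{rd}}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bC}{\mathbb C}
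\newcommand{\bF}{\mathbb F}\newcommand{\bH}{\mathbb H}\newcommand{\bT}{\mathbb T}
\newcommand{\barQ}{\overline{\mathbb Q}}
\newcommand{\gG}{\mathbf G}\newcommand{\gP}{\mathbf P}\newcommand{\gM}{\mathbf M}
\newcommand{\gN}{\mathbf N}\newcommand{\gZ}{\mathbf Z}\newcommand{\gQ}{\mathbf Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}\newcommand{\sF}{\mathscr F}\newcommand{\sI}{\mathscr I}
\newcommand{\fG}{\mathfrak G}\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\La}{\Lambda}\newcommand{\la}{\lambda}
\newcommand{\hh}{\mathsf h}\newcommand{\bs}{\mathbf s}
\newcommand{\noi}{\medskip\noindent}

\begin{document}

\title{On the action of the decomposition group on the ordinary cohomology of Shimura varieties}
\author{Claude}
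\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the ordinary part of the \'etale cohomology of a quaternionic Hilbert modular variety, in any degree and with $p$-power torsion coefficients, has a filtration that is stable under the decomposition group at $p$ and whose graded pieces are built from explicit characters with values in the Hecke algebra at $p$. This extends a theorem of Spie{\ss} from curves to arbitrary dimension. More generally we treat Shimura varieties of abelian type whose group is quasi-split at $p$, under a standard assumption on the centre. No condition is imposed on $p$, on its ramification, on the tame level or on the residual representations.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $F$ be a totally real field, $D$ a quaternion algebra over $F$ and $\Sigma$ the set of real places that split $D$. Put $d=\#\Sigma$ and assume $d\ge1$. Let $X$ be the tower of Shimura varieties of $D^*/F^*$ at a prime $\fp\mid p$, and let $\chi$ be a bounded character of $F_\fp^*$ with values in an Artinian local algebra $A$ over a $p$-adic field $E$. To these data Spie{\ss} \cite{Sp} attaches Galois modules $\bH^n_{\varpi\text{-ad}}(X_{\barQ};A(\chi),E)$. His main result (\cite{Sp}, Thms.\ 5.27 (a) and 5.35 (a)) concerns the case $d=1$. It says that the decomposition group at $\fp$ acts on $\bH^1$, or on its interior part in the case of modular curves, through two explicit characters. The proof decomposes the Jacobian into automorphic factors and uses that $H^1$ of a curve is torsionfree. For $d>1$ one has to allow for torsion and for cohomology in several degrees, and such classes cannot in general be reached from classical eigenforms. In this paper we prove the reciprocity law for all $d$ by a geometric argument that makes no use of automorphic forms.

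\noi{\bf Quaternionic Hilbert modular varieties.} Fix embeddings of $\barQ$ into $\bC$ and $\barQ_p$. Every $\tau\in\Sigma$ then induces a prime of $F$ above $p$. Let $\cS$ be a set of primes above $p$ that contains these primes, assume that $D$ is split at $\cS$, and let $X$ be the tower at $\cS$. Let $\fG$ be the decomposition group of the reflex field. It permutes $\Sigma$. For $I\subseteq\Sigma$ let $\fG_I=\Gal(\barQ_p/L_I)$ be the stabilizer of $I$. There is a reflex norm $r_I:L_I^*\to F_\cS^*$ (see \eqref{rI}), and for a bounded character $\chi:F_\cS^*\to A^*$ we define $\psi_I:\fG_I\to A^*$ by
\[
\psi_I(\rec(a))=\cyc(\rec(a))^{-\#I}\,\chi(r_I(a))^{-1}.
\]

\begin{theoremintro}[see Theorem \ref{thm:quat}]
There are finitely generated $A$-modules $\bH^n_I$ on which $\fG_I$ acts by $\psi_I$, and a Hecke and $\fG$-equivariant spectral sequence
\[
E_1^{-i,n+i}=\bigoplus_{\#I=i}\bH^n_I\ \Longrightarrow\ \bH^n_{\varpi\text{\rm-ad},c}(X_{\barQ};A(\chi),E).
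\]
It degenerates if the residual characters of $\psi_I$ and $\psi_{I'}$ are different whenever $\#I\ne\#I'$.
\end{theoremintro}

The subscript $c$ refers to compact supports and can be omitted unless $D=M_2(F)$. For $d=1$ the two characters are those of \cite{Sp}, and the condition for degeneration is his condition $\overline\chi^2\ne\alpha$. The theorem is deduced from a statement with coefficients in $\cO_E/\varpi^m$, which also describes the ordinary cohomology itself, with or without supports.

\noi{\bf Shimura varieties of abelian type.} The general result is Theorem \ref{thm:main}. Let $\gP=\gM\gN$ be a parabolic subgroup over $\bQ_p$ of the group of a Shimura datum of abelian type. The $\gP$-ordinary cohomology is the abutment of a spectral sequence indexed by the $\gM$-conjugacy classes of conjugates $\la$ of the Hodge cocharacter in $\gM$. We prove that all its terms are admissible. If $\la$ is central in $\gM$, with field of definition $L_\la$, then $\rec(a)$ acts on the $\la$-th term as
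\[
\cyc(\rec(a))^{-c(\la)}\cdot \mathrm{Norm}_{L_\la/\bQ_p}(\la(a)),\qquad a\in L_\la^*,
\]
where $c(\la)$ is the number of roots in $\gN$ that are positive on $\la$. When $\gP$ is a Borel subgroup every $\la$ is central. Thus Hida's ordinary part of the cohomology, torsion included, is an ordinary Galois module.

\noi{\bf Relation to earlier work.} For curves, filtrations of this kind go back to Mazur and Wiles \cite{MW}, Wiles \cite{Wi} and Ohta \cite{Oh}. In higher dimension the results known to us are of two types. The first concerns the Galois representations of eigenforms and Hida families (e.g.\ \cite{TU}), which can be carried over to cohomology when a control theorem is available after a suitable localization (e.g.\ \cite{She}). The second concerns Eichler--Shimura filtrations on cohomology tensored with $\bC_p$ (\cite{BCGP}, \cite{DRW}). Neither gives the action of Frobenius and inertia on torsion classes.

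The idea of filtering cohomology by the preimages of Bruhat cells under the Hodge--Tate period map, and of using the dynamics of $U_p$ on the flag variety, is taken from Boxer and Pilloni \cite{BP}. Its use for ordinary Betti cohomology has been announced by Caraiani, Mantovan and Newton and by Caraiani, Newton and Rodr{\'\i}guez Camargo. Our main geometric input is the Igusa stack, conjectured by Scholze and constructed in \cite{Zh}, \cite{Ki}, \cite{DHKZ}. Section \ref{sec:untilt} is modelled on the compatibility of Hecke operators with Eisenstein series (\cite{BG}, \cite{Ha}), which on the Fargues--Fontaine curve is proved for coefficients prime to $p$. With $p$-torsion coefficients cohomology usually changes when the algebraically closed base field is enlarged, and that argument breaks down. We show, using the finiteness methods of \cite{S1}, that the ordinary part of the cohomology of each Bruhat stratum does not change.

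\noi{\bf What is not proved.} We do not determine the size of the terms $\bH^n_\la$. For non-central $\la$ we prove only admissibility; the Galois action is then not abelian in general, as the case $\gP=\gG$ shows. For non-proper varieties the groups twisted by $A(\chi)$ are treated only with compact supports.

\medskip
Section \ref{sec:J} sets up the ordinary part as a derived functor. The finiteness theorem is proved in Section \ref{sec:strata} and the reciprocity law in Section \ref{sec:untilt}. Section \ref{sec:main} contains the main theorems.

\section{Ordinary parts of compactly supported cohomology}
\label{sec:J}

\subsection{Notation and preliminary remarks}

Let $E/\bQ_p$ be a finite extension with valuation ring $\cO_E$ and uniformizer $\varpi$, and put $\La=\cO_E/\varpi^m$. The residue field of $\bC_p$ is denoted by $k$, and the absolute Frobenius of any v-stack by $\varphi$. The reciprocity map $\rec$ sends uniformizers to arithmetic Frobenius elements.

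By a \emph{space} we mean a locally spatial diamond $Y$ that is taut, i.e.\ quasi-separated and such that quasi-compact open subsets have quasi-compact closure. A locally spatial diamond that is partially proper over an affinoid perfectoid space is a space (\cite{S3}, \S18). The maximal Hausdorff quotient $[Y]$ of $|Y|$ is locally compact, and the preimage $Y_Q$ of a compact set $Q\subseteq[Y]$ is a spatial diamond. We write $\Gamma_c(Y,\sF)$ for the sections of an \'etale sheaf with quasi-compact support, and $H^n_c$ for the derived functors. Since our coefficients are $p$-torsion, we prove the few formal properties that we need.

\begin{lemma}\label{lem:Hc}
(a) The functors $H^n_c(Y,\cdot)$ commute with filtered colimits.

\noindent(b) If $f:Y'\to Y$ is quasi-compact then $R\Gamma_c(Y',\cdot)=R\Gamma_c(Y,Rf_*\,\cdot)$. If $j:U\to Y$ is the preimage of an open subset of $[Y]$ then $R\Gamma_c(U,\cdot)=R\Gamma_c(Y,j_!\,\cdot)$.

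\noindent(c) If $Y=\varprojlim Y_i$ is a cofiltered limit with quasi-compact transition maps and $\sF$ is a sheaf on some $Y_{i}$, then $H^n_c(Y,\sF)=\varinjlim H^n_c(Y_i,\sF)$.

\noindent(d) If $Y$ lies over a geometric point $\Spa(C,C^+)$ then $H^n_c(Y,\La)$ does not change under base change to $\Spa(C,\cO_C)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the morphism from the \'etale topos of $Y$ to $[Y]$. Then $\Gamma_c(Y,\cdot)=\Gamma_c([Y],\nu_*\,\cdot)$ and $\nu_*$ preserves injectives. The quasi-compact open neighbourhoods of a fibre $Y_y$ are cofinal with the preimages of the neighbourhoods of $y$. Hence $(R^n\nu_*\sF)_y=H^n(Y_y,\sF)$ by (\cite{S3}, Prop.\ 14.9). So $R\nu_*$ commutes with filtered colimits and with $j_!$, and (a) and the second half of (b) follow from the corresponding facts for locally compact spaces. The support of $f_*s$ is the closure of the image of the support of $s$. Therefore $\Gamma_c(Y',\cdot)=\Gamma_c(Y,f_*\,\cdot)$, which gives the first half of (b). Part (c) follows from (a), (b) and loc.\ cit. In (d) the fibre of the base change map $f$ over a geometric point is again a geometric point. So $Rf_*\La=\La$, and (b) applies.
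\end{proof}

\subsection{The functor $J$}

Let $H$ be a $p$-adic Lie group and let $N$ be a closed normal subgroup that is an increasing union of compact open subgroups $N'$. Put $M=H/N$. For a smooth $\La[H]$-module $V$ we set
\[
J(V)=\varinjlim_{N'}V^{N'},
\]
where the transition maps are the traces $v\mapsto\sum_{n\in N''/N'}nv$. This is a left exact functor to smooth $M$-modules. Its derived functors occur in \cite{Em} and \cite{He}.

Suppose that $H$ acts continuously on a space $Y$. We call a compact subgroup \emph{small} if it lies in a compact open subgroup $H'$ for which $Y\to Y/H'$ is an $H'$-torsor over a space. We call $Y$ an \emph{$H$-space} if all compact subgroups of $N$ are small. Let $\Sh(Y,H)$ be the category of \'etale sheaves of $\La$-modules on the stack $[Y/H]$, i.e.\ of compatible systems of sheaves on the quotients $Y/H'$ as in (\cite{Sp}, \S3.3). We denote by $RJ(Y,\sF)\in D^+(M)$ the right derived functor of $\sF\mapsto J(\Gamma_c(Y,\sF))$, and by $J^n(Y,\sF)$ its cohomology. Here $D^+(M)$ is the derived category of smooth $\La[M]$-modules. If $\sF=\La$ we omit it.

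Let $\sI\in\Sh(Y,H)$ be injective and let $H'$ be small and open. The restriction of $\sI$ to $Y/H'$ is injective, since restriction has an exact left adjoint. For a compact $H'$-stable $Q\subseteq[Y]$ the functor of sections supported on $Y_Q$ has an exact left adjoint as well. So $\Gamma_c(Y,\sI)$ is a filtered union of injective smooth $H'$-modules. Passing to the limit by Lemma \ref{lem:Hc} (c), we see that for every small $H'$ the sheaf $\sI$ is $\Gamma_c(Y/H',\cdot)$-acyclic and the module $\Gamma_c(Y,\sI)$ is $H'$-acyclic. It follows that
\begin{equation}\label{Jn}
J^n(Y,\sF)=\varinjlim_{N'}H^n_c(Y/N',\sF),\qquad
H^n(M_0,RJ(Y,\sF))=\varinjlim_{N'}H^n_c(Y/M_0N',\sF).
\end{equation}
In the second formula we assume that $H=M\ltimes N$ and that $M_0\subseteq M$ is a compact open subgroup such that $M_0N'$ is a small subgroup for a cofinal family of $N'$. By the first formula, Lemma \ref{lem:Hc} carries over to $RJ$. In particular we have excision triangles, and pull-back maps for equivariant quasi-compact morphisms.

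\begin{lemma}\label{lem:torsor}
Let $N=N_1\times N_2$ with both factors normal in $H$. Let $Y$ be an $H$-space that is an equivariant $N_2$-torsor over an $H/N_2$-space $A$. Then the trace induces an isomorphism $RJ(Y)\cong RJ(A)$.
\end{lemma}

\begin{proof}
We have $\Sh(Y,H)=\Sh(A,H/N_2)$. So it suffices to show that the trace map $\varinjlim\Gamma_c(Y/N',\sF)\to\Gamma_c(A,\sF)$ is bijective for every $\sF$, where $N'$ runs over the compact open subgroups of $N_2$. Let $U\subseteq A$ be quasi-compact and open. Since $\varinjlim Y/N'=A$ as \'etale sheaves, the map $Y/N'\to A$ has a section $e$ over $U$ for large $N'$. Over $U$ each $Y/N'$ is therefore a disjoint union of finite \'etale covers. Thus the trace is defined, and $e(U)$ is open and closed in the preimage of $U$. A section of $\sF$ supported in $U$ lifts along $e$, which proves surjectivity. A quasi-compact subset of $Y/N'$ lying over $U$ is mapped into $e(U)$ after enlarging $N'$, which proves injectivity.
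\end{proof}

\begin{lemma}\label{lem:affine}
Let $Y$ be an $H$-space with an invariant map to $\Spd\bQ_p$. Let $A\to Y$ be an equivariant torsor under a vector bundle of rank $r$ over the untilted structure sheaf $\cO^\sharp$. Then there is a canonical isomorphism $RJ(A)\cong RJ(Y,\La(-r))[-2r]$.
\end{lemma}

\begin{proof}
Let $f:\overline A\to Y$ be the projective completion and $j:A\to\overline A$ the inclusion. By Lemma \ref{lem:Hc} (b) we have $RJ(A)=RJ(Y,Rf_*j_!\La)$. The stalks of $Rf_*j_!\La$ are the cohomology of a projective space relative to a hyperplane. By Lemma \ref{lem:Hc} (d) and (\cite{Hu}, Thm.\ 3.7.2) they can be computed algebraically, over an algebraically closed field of characteristic $0$. Hence $Rf_*j_!\La$ is concentrated in degree $2r$, where the class $c_1(\cO(1))^r$ identifies it with $\La(-r)$.
\end{proof}

By construction the isomorphisms of both lemmas commute with quasi-compact base change, with traces for finite \'etale base change, and with isomorphisms of the data.

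\section{Bruhat strata of Shimura varieties}
\label{sec:strata}

\subsection{Definitions and basic properties}
\label{sub:def}

Fix a Shimura datum of abelian type and of dimension $d$. We assume that the rational points of the centre of its group are discrete in the finite adelic points. This holds for adjoint data and for data of Hodge type. Let $\gG$ be the base change of the group to $\bQ_p$. For a $\bQ_p$-group denoted by a bold letter, the italic letter denotes its $\bQ_p$-points. Let $L\subset\barQ_p$ be the completion of the reflex field and $\fG=\Gal(\barQ_p/L)$. Fix a tame level $K^p$ with Hecke algebra $\bT$. Let $X_K$ be the Shimura variety of level $KK^p$, and let $\cX=\varprojlim_K X_K^\diamond$, a diamond over $\Spd L$. We let $G$ act on the left by $g\cdot x=xg^{-1}$. All sufficiently small $K$ act freely.

Let $\mu$ be the Hodge cocharacter, normalized as in \cite{DHKZ}, and let $\xi$ generate the kernel of $B_{\rm dR}^+\to\cO^\sharp$. Let $\Fl$ be the Schubert cell of $\mu(\xi)^{-1}$ in the $B_{\rm dR}^+$-affine Grassmannian. It is the diamond of a flag variety over $L$ (\cite{SW}, Prop.\ 19.4.2). Modifying the trivial bundle on the Fargues--Fontaine curve gives a map $\Fl\to\Bun_\gG$. We use two results about the Hodge--Tate period map $\pi:\cX\to\Fl$.

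\noi(I) (\cite{DHKZ}, Thm.\ I and \cite{Ki}, Def.\ 5.4.) \emph{There are a v-stack $\Igs$ over $\Bun_\gG$ and an isomorphism
\[
\cX\cong\Igs\times_{\Bun_\gG}\Fl,
\]
compatible with the Hecke action away from $p$. Under it $\pi$ is the second projection, $G$ acts through the second factor, and the absolute Frobenius of $\cX$ is $\mathrm{id}\times\varphi$.}

\noi(II) (\cite{BP}, \S4.4 and \cite{RC}.) \emph{If $K$ is neat, then $X_K$ has a smooth projective toroidal compactification $\overline X_K$ with strict normal crossings boundary, and $\pi$ extends to the limit of the normalizations of $\overline X_K$ in the tower.} In particular $[X_{K,C}]\to K\backslash[\Fl_C]$ extends continuously to $[\overline X_{K,C}]$ for every complete algebraically closed field $C\supseteq\bC_p$.

\medskip
In (I) any $K^p$ is allowed. Indeed, by our assumption on the centre $K^p$ acts freely at infinite level, so we may divide the diagram at infinite level by it. The hypothesis that the datum is of abelian type is used only through (I).

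Let $\gP=\gM\gN$ be a parabolic subgroup of $\gG$. Let $\overline\gP=\gM\overline\gN$ be the opposite parabolic and $\gZ$ the connected centre of $\gM$. Let $\Omega$ be the set of $\gM$-conjugacy classes of geometric cocharacters $\la$ of $\gM$ that are $\gG$-conjugate to $\mu$. By the Bruhat decomposition, the $\gP$-orbits in $\Fl_{\bC_p}$ are the orbits $\Fl_\la$ of the points $\la(\xi)^{-1}$ for $\la\in\Omega$. The Lie algebra of the stabilizer of $\la(\xi)^{-1}$ is the sum of the weight spaces of $\la$ of weight $\ge0$. So the codimension of $\Fl_\la$ is
\[
c(\la)=\dim\,(\text{weight $1$ part of }\Lie\gN).
\]
We put $Y_\la=\pi^{-1}(\Fl_\la)\subseteq\cX_{\bC_p}$. Let $\fG_\la=\Gal(\barQ_p/L_\la)$ be the stabilizer of $\la$ in $\fG$. We call $\la$ \emph{central} if it factors through $\gZ$. In that case we define
\[
r_\la=\mathrm{Norm}_{L_\la/\bQ_p}\circ\la:\ \Res_{L_\la/\bQ_p}\mathbb G_m\longrightarrow\gZ .
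\]

Choose $t\in Z$ such that the eigenvalues of $t$ on $\Lie\gN$ have absolute value $<1$. We consider compact open subgroups that act freely on $\cX$ and have an Iwahori factorization
\begin{equation}\label{iwahori}
K=\overline N_0M_0N_0,\qquad tN_0t^{-1}\subseteq N_0,\qquad t^{-1}\overline N_0t\subseteq\overline N_0 .
\end{equation}
They form a neighbourhood basis of $1$ (\cite{Ca}, Prop.\ 1.4.4). Put $N_j=t^{-j}N_0t^j$ and $\overline N_j=t^{-j}\overline N_0t^j$, and for $j\le l$ put
\[
K_{j,l}=t^{-j}Kt^j\cap t^{-l}Kt^l=\overline N_lM_0N_j .
\]
The groups $N_j$ exhaust $N$, and $\bigcap_lK_{j,l}=M_0N_j$. Hence $\cX_{\bC_p}$ and the $Y_\la$ are $P$-spaces.

By \eqref{Jn} and Lemma \ref{lem:Hc} (c), the group $H^n(M_0,RJ(\cX_{\bC_p}))$ is the colimit of the groups $H^n_c(X_{K_{j,l},\bC_p},\La)$ under pull-back in $l$ and trace in $j$. The terms with $j=l$ are cofinal. If we identify them by means of $t$, the transition maps become the Hecke operator $U_t=[KtK]$. Analytic and algebraic cohomology agree by (\cite{Hu}, Thm.\ 3.7.2), so we obtain Hida's ordinary part:
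\begin{equation}\label{hida}
H^n(M_0,RJ(\cX_{\bC_p}))=H^n_c(X_{K,\barQ},\La)[U_t^{-1}]=H^n_c(X_{K,\barQ},\La)^{\ord}.
\end{equation}

In the following $\hh^n$ denotes one of the cohomological functors
\begin{equation}\label{functors}
\hh^n=H^n(\cdot)\qquad\text{or}\qquad\hh^n=\Ext^n_{M'}(W,\cdot)
\end{equation}
on $D^+(M)$. Here $M'\subseteq M$ is an open subgroup contained in the product of $Z$ and a compact open subgroup, and $W$ is a finite smooth $\La[M']$-module. The group $Z$ acts on these functors. There is a compact open normal subgroup $M_0$ of $M'$ that acts trivially on $W$, and the ring $\La[M'/M_0]$ is noetherian. By the Hochschild--Serre spectral sequence and (\cite{Em}, Lemma 3.4.4), the functors $\Ext^n_{M'}(W,\cdot)$ therefore commute with filtered colimits of modules and are finite on admissible modules. In particular Lemma \ref{lem:Hc} (c) holds for $\hh^n(RJ(\cdot))$.

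\subsection{Finiteness and change of the base field}

\begin{prop}\label{prop:finite}
Let $\la\in\Omega$. The $M$-modules $J^n(Y_\la)$ are admissible. For every geometric point $\Spa(C,C^+)\to\Spa\bC_p$ the pull-back $RJ(Y_\la)\to RJ(Y_{\la,(C,C^+)})$ is an isomorphism.
\end{prop}

We need two lemmas. Let $C\supseteq\bC_p$ be complete and algebraically closed. Recall that almost finitely generated $\cO_C$-modules are closed under submodules, quotients and extensions (\cite{S1}, \S2).

\begin{lemma}\label{lem:compact}
Let $\overline X$ be smooth and proper over $C$, and let $j$ be the inclusion of the complement of a strict normal crossings divisor. Let $Q'\subseteq Q$ be compact subsets of $[\overline X]$ such that $Q$ is a neighbourhood of $Q'$. Then the image of
\[
H^n(\overline X_Q,j_!\cO^+/p)\longrightarrow H^n(\overline X_{Q'},j_!\cO^+/p)
\]
is almost finitely generated.
\end{lemma}

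\begin{proof}
Suppose first that the divisor is empty. We use Wilder's argument (cf.\ \cite{Br}, II.17) and write $H^n(Q)$ for the cohomology. Assume the lemma for $n-1$. Fix $Q$, and call a compact set $B$ \emph{good} if it has a compact neighbourhood $B^+\subseteq Q$ such that $H^n(Q)\to H^n(B^+)$ has almost finitely generated image. By (\cite{S1}, Lemmas 5.2 and 5.6 (ii)) every interior point of $Q$ has a good neighbourhood. So it suffices to show that the union of two good sets $B_1,B_2$ is good.

Choose compact neighbourhoods $B_i'$ of $B_i$ in the interior of $B_i^+$. Let $V$ be the kernel of $H^n(Q)\to H^n(B_1^+)\oplus H^n(B_2^+)$. The quotient $H^n(Q)/V$ is almost finitely generated. By Mayer--Vietoris, the image of $V$ in $H^n(B_1'\cup B_2')$ lies in the image of
\[
H^{n-1}(B_1^+\cap B_2^+)\longrightarrow H^{n-1}(B_1'\cap B_2')\longrightarrow H^n(B_1'\cup B_2').
\]
This image is almost finitely generated by induction. Hence $B_1\cup B_2$ is good.

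In general we use induction on the number of components of the divisor. Let $i$ be the inclusion of one component. There is an exact sequence
\[
0\to j_!\cO^+/p\to j'_!\cO^+/p\to i_*j''_!\cO^+/p\to0,
\]
in which $j'$ and $j''$ involve only the other components. Here we use $i^{-1}(\cO^+/p)=\cO^+/p$ (\cite{S2}, Lemma 3.14). Now compare the long exact sequences for $Q$, for $Q'$ and for an intermediate compact neighbourhood, as in the previous paragraph.
\end{proof}

\begin{lemma}\label{lem:length}
Let $V$ and $V_0$ be $\cO_C/p$-modules. Assume that $V_0$ is almost finitely generated and that every finitely generated submodule of $V$ embeds into $V_0$. Then $V$ is almost finitely generated.
\end{lemma}

\begin{proof}
Normalize the valuation by $v(p)=1$. For a finitely generated $\cO_C/p$-module $B$ let $\ell(B)$ be the infimum of $v$ on its Fitting ideal over $\cO_C$. This function is additive in short exact sequences. For finitely presented modules this follows from the theory of elementary divisors, and the general case follows by passing to the limit over the relations.

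Let $\epsilon>0$ be rational. Then $p^\epsilon V_0$ lies in a module with $r$ generators for some $r$. So $\ell\le r$ on the finitely generated submodules of $p^\epsilon V$. Choose such a submodule $B$ for which $\ell(B)$ is within $\epsilon$ of the supremum. For every larger one $B'$ we have $\ell(B'/B)<\epsilon$, hence $p^\epsilon B'\subseteq B$. Thus $p^{2\epsilon}V\subseteq B\subseteq V$.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:finite}]
By Lemma \ref{lem:Hc} (d) we may assume $C^+=\cO_C$. Admissible modules form a Serre subcategory. By excision and d\'evissage it therefore suffices to treat the coefficients $\bF_p$ and the space $Y=\pi^{-1}(\Delta)\subseteq\cX_C$, where $\Delta\subseteq\Fl_C$ is a closed union of $\gP$-orbits. Let $K$ be a neat pro-$p$ group as in \eqref{iwahori}, and put
\[
\mathsf J^n(\sF)=H^n(M_0,RJ(Y,\sF))=\varinjlim_jH^n_c(Y/M_0N_j,\sF).
\]
We will show that $\mathsf J^n(\bF_p)$ is finite and independent of $C$. The second assertion then follows by passing to the colimit over $K$. The first follows by induction on $n$ from the spectral sequence $H^r(M_0,J^s(Y))\Rightarrow\mathsf J^{r+s}(\bF_p)$, as in (\cite{Sp}, Cor.\ 3.32).

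\noi\emph{Step 1. There is a $K$-stable compact neighbourhood $V\subseteq[\Fl_C]$ of $K\Delta$ such that every neighbourhood of $\Delta$ contains $t^{-l}V$ for $l\gg0$.}

Exhaust $[\overline\gN_C]$ by an increasing sequence of relatively compact open sets $O_i$. Since $\overline\gN\gP$ is open in $\gG$, the maps $\overline\gN\times\gP\to\Fl_C$, $(n,g)\mapsto ngx$ are smooth for $x\in\Delta(C)$. So the sets $O_i\Delta$ are open. Their union contains the compact set $K\Delta=\overline N_0\Delta$. As $K$ is compact, the union also contains a $K$-stable compact neighbourhood $V$ of $K\Delta$. Then $V\subseteq O_i\Delta$ for some $i$, and $t^{-l}V\subseteq(t^{-l}O_it^l)\Delta$. The sets $t^{-l}O_it^l$ shrink to $1$ and $\Delta$ is proper. This proves the claim.

After replacing $t$ by a power we may assume that the sets $V_l=t^{-l}V$ decrease. Their intersection is $\Delta$, and $V_l$ is stable under $K_{l,l}$.

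\noi\emph{Step 2. The module $\mathsf J^n(\cO^+/p)$ is almost finitely generated.} Here $\cO^+/p$ is the restriction to $Y$ of the equivariant sheaf given by the sheaves $\cO^+/p$ on the $X_{K,C}$.

Let $\mathsf I_l$ be the image of
\[
H^n_c(\pi^{-1}(V_l)/K_{l,l},\cO^+/p)\longrightarrow H^n_c(Y/M_0N_l,\cO^+/p)\longrightarrow\mathsf J^n(\cO^+/p).
\]
The action of $t^l$ identifies $\mathsf I_l$ with $\mathsf I_0$. For $l=0$ the first map factors through restriction to $\pi^{-1}(K\Delta)/K$. So $\mathsf I_0$ is almost finitely generated by (II) and Lemma \ref{lem:compact}.

We have $Y/M_0N_j=\varprojlim_l\pi^{-1}(V_l)/K_{j,l}$. By Lemma \ref{lem:Hc} (c), a class on $Y/M_0N_j$ comes from $\pi^{-1}(V_l)/K_{j,l}$ for all $l\gg0$. The map $M_0N_l/M_0N_j\to K_{l,l}/K_{j,l}$ is bijective. Hence $Y/M_0N_j\to Y/M_0N_l$ is the base change of $\pi^{-1}(V_l)/K_{j,l}\to\pi^{-1}(V_l)/K_{l,l}$, and the two trace maps are compatible. So the image of the class in $\mathsf J^n(\cO^+/p)$ lies in $\mathsf I_l$ for all $l\gg0$. Now apply Lemma \ref{lem:length}.

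\noi\emph{Step 3. Finiteness.} Let $p^\flat\in\bC_p^\flat$ have the same absolute value as $p$, and let $\fm$ be the maximal ideal of $\cO_{C^\flat}$. Consider the \'etale sheaves
\[
\cA_i=\widehat\cO^{\flat+}/(p^\flat)^i,\qquad
\mathcal Q=\widehat\cO^\flat/\fm\widehat\cO^{\flat+}=\fm\otimes_{\cO_{C^\flat}}\varinjlim_i\cA_i ,
\]
where the transition maps are multiplication by $p^\flat$. We have $\cA_1=\cO^+/p$, exact sequences $0\to\cA_1\to\cA_{i+1}\to\cA_i\to0$, and semilinear Frobenius isomorphisms $\cA_i\cong\cA_{pi}$. By Step 2 the modules $\mathsf J^n(\cA_i)$ thus satisfy the hypotheses of (\cite{S1}, Lemma 2.12). That lemma gives an integer $r$ and almost isomorphisms $\mathsf J^n(\cA_i)\cong(\cO_{C^\flat}/(p^\flat)^i)^r$ that are compatible with the transition maps and with Frobenius. Since $\fm$ is flat, we get an actual isomorphism
\[
\mathsf J^n(\mathcal Q)\cong(C^\flat/\fm)^r
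\]
under which $\varphi$ is the coordinatewise Frobenius.

The map $\varphi-1$ is bijective on $\fm\widehat\cO^{\flat+}$. So the Artin--Schreier sequence gives an exact sequence $0\to\bF_p\to\mathcal Q\xrightarrow{\varphi-1}\mathcal Q\to0$. On $C^\flat/\fm$ the map $\varphi-1$ is surjective with kernel $\bF_p$. We conclude that $\mathsf J^n(\bF_p)$ has dimension $r$ and that the natural map
\begin{equation}\label{primitive}
\mathsf J^n(\bF_p)\otimes_{\bF_p}C^\flat/\fm\longrightarrow\mathsf J^n(\mathcal Q)
\end{equation}
is bijective.

\noi\emph{Step 4. Independence of $C$.} On a quasi-compact open subset of a variety in the tower, the cohomology of $\cA_i$ is almost computed by the \v Cech complex of a finite affinoid perfectoid pro-\'etale cover (\cite{S1}, Lemmas 4.10 and 5.10). Hence it almost commutes with the flat base change $\cO_{\bC_p^\flat}\to\cO_{C^\flat}$. By a limit argument the same holds for quasi-compact closed generalizing subsets. The compactly supported cohomology of a relatively compact open set is the cohomology of its closure relative to its boundary. Taking colimits, we see that $\mathsf J^n(\cA_i)$ almost commutes with base change. So $\mathsf J^n(\mathcal Q)$ commutes with base change. By \eqref{primitive} the pull-back map on $\mathsf J^n(\bF_p)$ becomes bijective after tensoring with $C^\flat/\fm$. It is therefore bijective.
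\end{proof}

\section{Change of the untilt}
\label{sec:untilt}

In this section $\la\in\Omega$ is central. We work on perfectoid spaces $S$ over $k$ and put $\bs=\Spd\bC_p$. A map $u:S\to\bs$ defines a divisor $\infty_u$ on the relative Fargues--Fontaine curve $\mathscr C_S$.

\subsection{Lubin--Tate periods}

Let $\sigma\in\fG_\la$ have image $\rec(a)$ in $\fG_\la^{\rm ab}$, where $a\in L_\la^*$. Then $\sigma$ acts on $k$ by $x\mapsto x^{p^r}$ for some $r\in\bZ$, and
\[
\gamma=\varphi^{-r}\circ\Spd(\sigma)
\]
is an automorphism of $\bs$ over $k$. Since $\varphi_S$ induces the identity of $\mathscr C_S$, we have $\infty_{\gamma u}=\infty_u$. The two structure maps from this divisor to $\Spa\bC_p$ differ by $\sigma$.

Let $\cL_{\la,u}$ be the $\gZ$-bundle obtained by modifying the trivial bundle at $\infty_u$ by $\la(\xi)^{-1}$. It is the push-out along $r_\la$ of the line bundle $\cO(\infty'_u)$ on $\mathscr C_S\otimes L_\la$, where $\infty'_u$ is the graph of $\infty_u\to\Spa L_\la$. In particular $\cL_{\la,\gamma u}=\cL_{\la,u}$.

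Choose a uniformizer $\pi_\la$ of $L_\la$. The period $f$ of the associated Lubin--Tate group is a section of $\cO(1)$ on $\mathscr C_\bs\otimes L_\la$ with divisor $\infty'_{\rm id}$ (\cite{FS}, \S II.2.1). Write $a=\pi_\la^na_0$ with $a_0$ a unit. The Frobenius of $L_\la$ multiplies $f$ by $\pi_\la$, and $\sigma(f)=a_0^{-1}f$ by Lubin--Tate theory. Hence $\gamma^*f=a^{-1}f$.

Let $\cL_\la$ be the push-out of $\cO(1)$ along $r_\la$. It comes from an isocrystal over $k$. Multiplication by $u^*f$ gives isomorphisms
\begin{equation}\label{LT}
\iota_u:\cL_{\la,u}\xrightarrow{\ \sim\ }\cL_\la\qquad\text{with}\qquad\iota_{\gamma u}=\iota_u\circ r_\la(a)^{-1}.
\end{equation}

\subsection{Reduction to the parabolic subgroup}

Let $\cB$ be the stack over $k$ of $\gP$-bundles $\cP$ on the curve together with an isomorphism $\cP/\gN\cong\cL_\la\times^\gZ\gM$. The group $M$ acts on $\cB$, because it centralizes $\gZ$.

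Let $L^+\gP$ be the positive loop group. It acts on $\Fl$ through $\gP$, and the affine Grassmannian of $\gP$ injects into that of $\gG$. So $\Fl_\la$ is also the $L^+\gP$-orbit of $\la(\xi)^{-1}$ in the Grassmannian of $\gP$. A point $y\in\Fl_\la(S)$ over $u$ thus defines a $\gP$-bundle $\cP_y$ that is trivialized outside $\infty_u$. Since $\la$ is central, $\cP_y/\gN=\cL_{\la,u}\times^\gZ\gM$. We obtain a map
\[
\rho:\Fl_\la\longrightarrow\cB\times_k\bs,\qquad y\longmapsto(\cP_y,\iota_u,u),
\]
which is equivariant for $P\to M$.

\begin{lemma}\label{lem:fibre}
The map $\rho$ is the composite of an $N$-torsor and of a sequence of torsors under vector bundles over $\cO_{\infty_u}$, of total rank $c(\la)$. This factorization is $P$-equivariant and is defined over $L_\la$.
\end{lemma}

\begin{proof}
Fix an $S$-point $(\cP,u)$ of the target. A point of the fibre of $\rho$ is a modification $\cP'$ of $\cP$ at $\infty_u$ of type $L^+\gP\,\la(\xi)\,L^+\gP$, together with a trivialization of $\cP'$. The bundle $\cP'/\gN$ is trivialized by $\iota_u$, and the trivialization of $\cP'$ has to lift this one. Thus we have to trivialize an $\gN$-bundle. The cohomology of the structure sheaf of the curve is pro-\'etale locally $\bQ_p$, placed in degree $0$ (\cite{FS}, Prop.\ II.2.5). By d\'evissage the trivializations therefore form an $N$-torsor.

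It remains to describe the space of modifications. Since $\la$ is minuscule, $L^+\gP$ acts on the orbit of $\la(\xi)$ through $\gP$. The stabilizer is the subgroup $\gQ\subseteq\gP$ on which $\la$ has weights $\le0$. So this space is $\cP|_{\infty_u}\times^\gP\gP/\gQ$. We have $\gM\subseteq\gQ$ and $\dim\gP/\gQ=c(\la)$. Let $\gN=\gN^1\supseteq\gN^2\supseteq\cdots$ be the descending central series. The fibre of $\gP/\gQ\gN^{i+1}\to\gP/\gQ\gN^i$ over the base point is a quotient of the vector group $\gN^i/\gN^{i+1}$, and $\gQ\gN^i$ acts on it by affine transformations. So each of these maps is a torsor under a $\gP$-equivariant vector bundle.
\end{proof}

\subsection{The reciprocity law}

\begin{prop}\label{prop:rec}
Let $\la,\la'\in\Omega$ be central and assume that they have the same image in the coinvariants $X_*(\gZ)_{\Gal(\barQ_p/\bQ_p)}$. Then there is an isomorphism
\[
\theta:\hh^n(RJ(Y_\la))\longrightarrow\hh^n(RJ(Y_{\la'}))
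\]
that commutes with $Z$ and $\bT$, and with $M$ if $\hh^n=H^n$. If $\sigma\in\fG_\la$ has image $\rec(a)$, then
\begin{equation}\label{theta}
\theta\circ\sigma\circ r_\la(a)^{-1}=\cyc(\sigma)^{-c(\la)}\,\theta .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. A correspondence.} By Kottwitz's classification of isocrystals for tori \cite{Ko} we may identify $\cL_\la$ and $\cL_{\la'}$, so that both cocharacters give the same stack $\cB$. We have $2c(\la)-d=\langle\det\Lie\gN,\la\rangle$, and the character $\det\Lie\gN$ is defined over $\bQ_p$. Hence $c:=c(\la)=c(\la')$.

Put $\mathcal Z=\Igs\times_{\Bun_\gG}\cB$. By (I), the map $Y_\la\to\mathcal Z\times_k\bs$ is a base change of $\rho$, and likewise for $\la'$. Put
\[
S=\bs\times_k\bs,\qquad Y_1=Y_\la\times_k\bs,\qquad Y_2=\bs\times_kY_{\la'},\qquad Y_{12}=Y_\la\times_{\mathcal Z}Y_{\la'}.
\]
Here $S$ is a perfectoid space and the other three lie over it. The group $H=P\times_MP$ acts on $Y_{12}$, and $H/(N\times N)=M$. By Lemma \ref{lem:fibre} each of the projections $Y_{12}\to Y_1$ and $Y_{12}\to Y_2$ is an $N$-torsor over a tower of affine bundles of total rank $c$. For the projection to $Y_1$ these are bundles for the second untilt, and for the projection to $Y_2$ they are bundles for the first.

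Let $Q\to S$ be an affinoid perfectoid space over $S$. Then $Y_{1,Q}$ and $Y_{2,Q}$ are $P$-spaces and $Y_{12,Q}$ is an $H$-space, all partially proper over $Q$. Fix a basis of $\bZ_p(1)(\bC_p)$. It trivializes the Tate twists of both untilts. Lemmas \ref{lem:torsor} and \ref{lem:affine} now give isomorphisms
\[
\alpha_i:\hh^n(RJ(Y_{i,Q}))\xrightarrow{\ \sim\ }\hh^{n+2c}(RJ(Y_{12,Q})),\qquad i=1,2,
\]
that are functorial in $Q$. Put $\Theta_Q=\alpha_2^{-1}\alpha_1$.

\noi\emph{Step 2. Constancy.} Let $s$ be a geometric point of $S$. By Prop.\ \ref{prop:finite}, pull-back identifies the source of $\Theta_s$ with $\hh^n(RJ(Y_\la))$ and its target with $\hh^n(RJ(Y_{\la'}))$. We obtain an isomorphism $\theta_s$ between these two groups. By functoriality it depends only on the image of the closed point of $s$ in $|S|$.

Let $x\in\hh^n(RJ(Y_\la))$ and $x'=\theta_s(x)$. We may assume that $s$ is the limit of its affinoid \'etale neighbourhoods $Q$. The elements $\Theta_Q(x)-x'\in\hh^n(RJ(Y_{2,Q}))$ vanish in the limit. By Lemma \ref{lem:Hc} (c) one of them is zero. Then $\theta_{s'}(x)=x'$ for all $s'$ in the image of $Q$, which is open. So $s\mapsto\theta_s(x)$ is locally constant. The space $S$ is connected, by (\cite{S3}, Thm.\ 19.5 (ii)) applied to $H^0$ with coefficients prime to $p$. Hence $\theta=\theta_s$ does not depend on $s$.

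The isomorphisms $\alpha_i$ come from $D^+(M)$ and commute with pull-back and trace for a change of $K^p$. So $\theta$ has the asserted equivariance properties.

\noi\emph{Step 3. The Galois action.} The element $\sigma$ acts by pull-back along the automorphism $1\times\Spd(\sigma)$ of $Y_\la$. Put
\[
\widetilde\gamma=\varphi^{-r}\circ(1\times\Spd(\sigma)),\qquad z=r_\la(a),\qquad\Phi=z\circ\widetilde\gamma .
\]
The absolute Frobenius acts trivially on equivariant \'etale topoi, so $\widetilde\gamma^*=\sigma$. The map $\Phi$ normalizes the action of $P$ by conjugation with $z$, which induces the identity of $M$. It therefore acts on $RJ(Y_\la)$, and $\Phi^*=\sigma\circ z^{-1}$.

Write a point of $Y_\la$ as a triple $(x,u,y)$, with $x$ a point of $\Igs$ and $y$ a modification at $\infty_u$. By (I) we have $\widetilde\gamma(x,u,y)=(x,\gamma u,y)$, where we use $\infty_{\gamma u}=\infty_u$. So $\Phi(x,u,y)$ has image $(x,\cP_{zy},\iota_{\gamma u})$ in $\mathcal Z$. The isomorphism $z:\cP_y\to\cP_{zy}$ identifies this image with $(x,\cP_y,\iota_{\gamma u}\circ z)$, and by \eqref{LT} the latter equals $(x,\cP_y,\iota_u)$. Thus $\Phi$ is an automorphism of $Y_\la$ over $\mathcal Z$.

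Consequently $\Phi\times1$ is an automorphism of $Y_{12}$, which we again call $\Phi$. It lies over $\gamma\times1$ on $S$, over $\Phi\times1$ on $Y_1$ and over $\gamma\times1$ on $Y_2$. It respects both factorizations of Lemma \ref{lem:fibre}. It fixes the chosen basis of $\bZ_p(1)$ for the second untilt and multiplies the one for the first untilt by $\cyc(\sigma)$. Hence
\[
\Phi^*\alpha_1=\alpha_1\Phi^*,\qquad\Phi^*\alpha_2=\cyc(\sigma)^{-c}\,\alpha_2\Phi^* .
\]
The automorphism $\gamma\times1$ of $Y_2$ commutes with the projection to $Y_{\la'}$. So we get
\[
\theta_s\circ\sigma\circ z^{-1}=\cyc(\sigma)^{-c}\,\theta_{(\gamma\times1)s}.
\]
By Step 2 this is \eqref{theta}.
\end{proof}

\section{The action of the decomposition group}
\label{sec:main}

\subsection{Shimura varieties of abelian type}

We keep the notation and assumptions of section \ref{sub:def}. For a functor $\hh^n$ as in \eqref{functors} put
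\[
\bH^n_c=\hh^n(RJ(\cX_{\bC_p})),\qquad\bH^n_\la=\hh^n(RJ(Y_\la)).
\]
By \eqref{hida} the choice $M'=M_0$, $W=\La$ gives $\bH^n_c=H^n_c(X_{K,\barQ},\La)^{\ord}$. The choice $\hh^n=H^n$ gives the colimit of these groups over $M_0$.

\begin{theorem}\label{thm:main}
(a) The modules $\bH^n_\la$ are admissible over $M$ if $\hh^n=H^n$, and finite otherwise. There is a spectral sequence
\begin{equation}\label{ss}
E_1^{-i,n+i}=\bigoplus_{c(\la)=i}\bH^n_\la\ \Longrightarrow\ \bH^n_c
\end{equation}
that is equivariant for $Z$, $\bT$ and $\fG$. An element $\sigma\in\fG$ maps $\bH^n_\la$ to $\bH^n_{\sigma\la}$.

\noi(b) Let $\la$ be central. Then $\fG_\la$ acts on $\bH^n_\la$ through $\fG_\la^{\rm ab}$, and
\[
\rec(a)\cdot x=\cyc(\rec(a))^{-c(\la)}\,r_\la(a)\cdot x\qquad\text{for all }a\in L_\la^*,\ x\in\bH^n_\la .
\]

\noi(c) If $\la$ and $\la'$ are central and have the same image in $X_*(\gZ)_{\Gal(\barQ_p/\bQ_p)}$, then $\bH^n_\la\cong\bH^n_{\la'}$ as modules over $Z$ and $\bT$.

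\noi(d) Assume that all $\la\in\Omega$ are central, e.g.\ that $\gP$ is a Borel subgroup. For $K$ as in \eqref{iwahori}, the cohomology without supports $H^n(X_{K,\barQ},\La)^{\ord}$ is also the abutment of a spectral sequence with the properties (a)--(c). These spectral sequences are compatible with shrinking $M_0$.
\end{theorem}

In particular the abutment has an increasing $\fG$-stable filtration, indexed by $0\le i\le d$, whose $i$-th graded piece is a subquotient of $\bigoplus\Ind_{\fG_\la}^\fG\bH^n_\la$. Here $\la$ runs over the $\fG$-orbits with $c(\la)=i$.

\begin{proof}
(a) The finiteness assertions follow from Prop.\ \ref{prop:finite}. The union $O_i$ of the orbits of codimension $\le i$ is open, $\gP$-stable and defined over $L$. The difference $O_i\setminus O_{i-1}$ is the disjoint union of the $\Fl_\la$ with $c(\la)=i$. Filter the sheaf $\La$ by its extensions by zero from the sets $\pi^{-1}(O_i)$. Applying $\hh^\bullet\circ RJ$ gives \eqref{ss}. The Hecke correspondences away from $p$ commute with $\pi$, so they act on the spectral sequence.

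(b) and (c) follow from Prop.\ \ref{prop:rec}, applied for (b) with $\la'=\la$. Taking $a=1$ in \eqref{theta} shows that the action factors through $\fG_\la^{\rm ab}$. It is continuous by Lemma \ref{lem:Hc} (c), so it is determined by the formula.

(d) Under Poincar\'e duality the operator $[KtK]$ is adjoint to $[Kt^{-1}K]$. Hence $H^n(X_{K,\barQ},\La)^{\ord}$ is dual to the $\overline\gP$-ordinary part of $H^{2d-n}_c(X_{K,\barQ},\La(d))$, and $z\in Z$ is adjoint to $z^{-1}$. We take the dual of the spectral sequence \eqref{ss} for $\overline\gP$, with $M'=M_0$ and $W=\La$, twisted by $\La(d)$. For $\overline\gP$ the codimension attached to a central $\la$ is $d-c(\la)$. By (b) the element $\rec(a)^{-1}$ acts on the twisted $\la$-th term as $\cyc(\rec(a))^{-c(\la)}r_\la(a)^{-1}$. So $\rec(a)$ acts on its dual by the formula in (b), and dualizing restores the order of the indices.

Replacing $K$ by $K_{0,l}$ changes neither of the two ordinary parts nor their pairing, because pull-back and trace are adjoint. If $M_0'\subseteq M_0$ is open then $\overline N_lM_0'N_0$ is a subgroup of $K_{0,l}$ for $l\gg0$. The pull-back to this level is dual to the trace map. Under \eqref{hida} the trace is the corestriction from $M_0'$ to $M_0$. This is a morphism of cohomological functors on $D^+(M)$, so it induces a morphism of spectral sequences.
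\end{proof}

\subsection{Quaternionic Hilbert modular varieties}

Let $F$, $D$, $\Sigma$ and $\cS$ be as in the introduction. The Shimura datum of $D^*/F^*$ is adjoint and of abelian type. Let $\gP$ be the product of the upper triangular Borel subgroups at the primes in $\cS$ and of the full groups at the other primes above $p$. Then $Z$ is the diagonal torus $T_\cS$, which we identify with $F_\cS^*$ by $\delta(x)=\mathrm{diag}(x,1)$.

We view $\Sigma$ as a set of homomorphisms $F_\cS\to\barQ_p$, and let $\Sigma_\fp$ consist of those that factor through $F_\fp$. For $I\subseteq\Sigma$ and $\tau:F_\cS\to\barQ_p$ put $e_I(\tau)=1$ if $\tau\in I$, $e_I(\tau)=-1$ if $\tau\in\Sigma\setminus I$, and $e_I(\tau)=0$ otherwise. The elements of $\Omega$ are the cocharacters $\la_I=\sum_\tau e_I(\tau)\delta_\tau$. They are all central, and $c(\la_I)=\#I$. The map $r_I=r_{\la_I}$ is given by
\begin{equation}\label{rI}
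\tau(r_I(a))=\prod_{g\in\Gal(\barQ_p/\bQ_p)/\fG_I}g(a)^{e_I(g^{-1}\tau)},\qquad a\in L_I^*.
\end{equation}

Fix an arbitrary level away from $\cS$. Write it as $K'K^p$, where $K'$ is the component at the primes above $p$ outside $\cS$. Let $X_e$ be the variety of level $\prod_{\fp\in\cS}K_1(\fp^e)$ at $\cS$, and put
\[
\fOrd^n(X_{\barQ},\La)=\varinjlim_eH^n(X_{e,\barQ},\La)^{\ord},\qquad
\fOrd^n_c(X_{\barQ},\La)=\varinjlim_eH^n_c(X_{e,\barQ},\La)^{\ord}.
\]
Let $A$ be an Artinian local $E$-algebra with residue field $E$ and let $\chi:F_\cS^*\to A^*$ be a bounded continuous character. Choose an $\cO_E$-order $A_0\subseteq A$ that contains the values of $\chi$. Put $M'=T_\cS\times K'$ and $W_m=(A_0/\varpi^m)(\chi^{-1})$, with $K'$ acting trivially. We define
\begin{equation}\label{Hdef}
\bH^n_{\varpi\text{-ad},c}(X_{\barQ};A(\chi),E)=\Bigl(\varprojlim_m\Ext^n_{M'}\bigl(W_m,RJ(\cX_{\bC_p},\cO_E/\varpi^m)\bigr)\Bigr)\otimes_{\cO_E}E .
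\end{equation}
The $m$-th term is formed over $\cO_E/\varpi^m$. Since $W_m$ is free over this ring, the term does not change if we replace both the ring and $W_m$ by those for a larger $m$ (cf.\ \cite{Sp}, Lemma 3.41). This provides the transition maps.

If $\cS=\{\fp\}$ and $D$ is a division algebra, then \eqref{Hdef} is the group $\bH^n_{\varpi\text{-ad}}(X_{\barQ};A(\chi),E)$ of \cite{Sp}. Indeed, by (\cite{Sp}, Prop.\ 2.2 and the proof of Prop.\ 4.11 (c)) the $m$-th term of his limit is $\Ext^n_{T_\fp}(W_m,\cdot)$ applied to the derived functor of Emerton's ordinary part. Evaluation at $1$ gives a morphism of functors $\mathrm{Ord}(V)\to V^{N_0}\to J(V)$. The resulting map to $R\Gamma(K',RJ(\cX_{\bC_p}))$ is a quasi-isomorphism by (\cite{Sp}, Prop.\ 4.11 (a), (b)) and \eqref{hida}.

\begin{theorem}\label{thm:quat}
Let $d\ge1$ be arbitrary.

\noi(a) Each of $\fOrd^n_c(X_{\barQ},\La)$ and $\fOrd^n(X_{\barQ},\La)$ is the abutment of a spectral sequence of modules over $T_\cS$, $\bT$ and $\fG$, with $E_1^{-i,n+i}=\bigoplus_{\#I=i}\mathbb O^n_I$. The group $\fG_I$ acts on $\mathbb O^n_I$ through $\fG_I^{\rm ab}$, and $\rec(a)$ acts as $\cyc(\rec(a))^{-\#I}\,r_I(a)$.

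\noi(b) There is a spectral sequence of finitely generated $A$-modules, equivariant for $\bT$ and $\fG$,
\[
E_1^{-i,n+i}=\bigoplus_{\#I=i}\bH^n_I\ \Longrightarrow\ \bH^n_{\varpi\text{\rm-ad},c}(X_{\barQ};A(\chi),E).
\]
The group $\fG_I$ acts on $\bH^n_I$ by the character $\psi_I$. As a module over $A$ and $\bT$, the term $\bH^n_I$ depends only on the numbers $\#(I\cap\Sigma_\fp)$ for $\fp\in\cS$.

\noi(c) Assume that the residual characters of $\psi_I$ and $\psi_{I'}$ differ on $\fG_I\cap\fG_{I'}$ whenever $\#I\ne\#I'$. Then the spectral sequence in (b) degenerates at $E_1$. So the abutment has an increasing $\fG$-stable filtration whose $i$-th graded piece is $\bigoplus\Ind_{\fG_I}^\fG\bH^n_I$, where $I$ runs over the $\fG$-orbits of subsets with $i$ elements.
\end{theorem}

\begin{proof}
(a) For large $e$ the level of $X_e$ at $p$ is of the form \eqref{iwahori}. Apply Theorem \ref{thm:main} at each such level and pass to the colimit.

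(b) Apply Theorem \ref{thm:main} to $\hh^n=\Ext^n_{M'}(W_m,\cdot)$. The spectral sequences consist of finite groups, so we may pass to the inverse limit over $m$. Each term of the limit is a profinite $\cO_E$-module. Its quotient by $\varpi$ is finite, by the long exact sequences attached to $0\to\cO_E/\varpi^{m-1}\to\cO_E/\varpi^m\to\cO_E/\varpi\to0$. Hence it is finitely generated. Now invert $\varpi$.

An element $z\in T_\cS$ is central in $M'$, so it acts on $\Ext^n_{M'}(W_m,\cdot)$ as it does on $W_m$, namely by $\chi(z)^{-1}$. Thus Theorem \ref{thm:main} (b) gives the character $\psi_I$. The image of $\la_I$ in the coinvariants is $(2\#(I\cap\Sigma_\fp)-\#\Sigma_\fp)_{\fp\in\cS}$. So the last assertion follows from Theorem \ref{thm:main} (c). The isomorphisms there are compatible with varying $m$, because the construction of $\theta$ is.

(c) Suppose that $E_r=E_1$. The components of $d_r$ are $A$-linear maps $\bH^n_I\to\bH^{n+1}_{I'}$ with $\#I'=\#I-r$. They commute with every $\sigma\in\fG_I\cap\fG_{I'}$, so they are killed by $\psi_I(\sigma)-\psi_{I'}(\sigma)$. By assumption this element is a unit for some $\sigma$. Hence $d_r=0$.
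\end{proof}

\begin{remarks}
(a) Let $d=1$. Then $L_I=F_\fp$, $r_\Sigma(a)=a$ and $r_\emptyset(a)=a^{-1}$. Put $\alpha=(\cyc\circ\rec)^{-1}$. After one Tate twist, $\rec(a)$ acts by $\alpha^{-1}(a)\chi(a)$ on the submodule and by $\chi^{-1}(a)$ on the quotient. These are the formulas of (\cite{Sp}, Thm.\ 5.27 (a)).

\noi(b) The hypothesis of Theorem \ref{thm:quat} (c) holds whenever the residual character of $\chi$ is locally constant. In that case the residual character of $\psi_I$ equals $\cyc^{-\#I}$ on an open subgroup of inertia.

\noi(c) Let $F$ be real quadratic, $p$ inert in $F$ and $D$ totally indefinite. Write $a\mapsto\bar a$ for the conjugation of $F_p$. The three graded pieces are built from the character $\chi|_{\bQ_p^*}$, from the induction to $\bQ_p$ of the character $\cyc^{-1}\cdot\chi(\bar a/a)$ of $F_p^*$, and from the character $\cyc^{-2}\cdot\chi^{-1}|_{\bQ_p^*}$. This is the shape of the Asai representation of an ordinary form.
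\end{remarks}

\end{document}
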